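\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm,enumitem,chngcntr}
\usepackage[margin=1in]{geometry}
\counterwithout{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title{On Good Locally Testable Codes with Linear-Time Encoding\\
from Sheaves on Towers of Coverings}
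\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct binary locally testable codes (LTCs) with constant rate, linear
distance and constant query complexity that are encoded by circuits of linear
size and logarithmic depth. The codes are explicit, their rate can be
arbitrarily close to $1$, and they can be decoded in linear time. Good codes
with linear-time encoding were previously known to be testable with $n^{\beta}$
queries, for any fixed $\beta>0$.

We start from the idea behind the tower paradigm of First and Kaufman: one sheaf,
pulled back along a tower of coverings, expands uniformly on all levels. We use
it to move equations down the tower. A system of local equations on a covering
is reduced to a much smaller system of the same kind on the base, and a codeword
records all the successive reductions of the message. These shrink so quickly
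that gap amplification can certify all of them at a constant total overhead.
\end{abstract}

\section{Introduction}

\paragraph{Locally Testable Codes.}
A code $C\subseteq\F_2^n$ is \emph{$q$-query $\mu$-testable} if some randomized
algorithm reads at most $q$ bits of a word $y$, always accepts when $y\in C$, and
rejects with probability at least $\mu\dist(y,C)$. Here $\dist$ is the relative
Hamming distance. A family of codes sharing the same $q$ and $\mu>0$ is a family
of (strong) \emph{locally testable codes}, or LTCs. It is \emph{good} if its rate
and relative distance are bounded away from $0$.

\paragraph{Linear-Time Encoding.}
Spielman \cite{Spi96} constructed good codes that are encoded and decoded in
linear time. In his thesis \cite{Spi95} he also proposed checking a received word
with a constant number of queries before decoding it, and noted that all codes
known to allow this had vanishing rate. Good LTCs were eventually found by Dinur,
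Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev
\cite{PK}. As far as we know, it has remained open whether the two results can
be combined:
\begin{center}
\emph{Are there good LTCs that can be encoded in linear time?}
\end{center}

\paragraph{Some Earlier Constructions.}
Viderman \cite{Vid15} showed that tensor powers of Spielman's codes are good,
encodable and decodable in linear time, and testable with $n^\beta$ queries for
any fixed $\beta>0$. This is the closest result known to us. The constant-query
codes of \cite{BS,Din,Mei,Vid13} have inverse polylogarithmic rate, so even
writing down a codeword takes superlinear time. The good LTCs of
\cite{DELLM,PK,LZ,FK24} are specified by parity checks, and encoding them with a
generator matrix takes quadratic time. The recent good LTCs of Gay and Jeronimo
\cite{GJ} are encoded in polynomial time by a convolution over a nonabelian
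group. Sparse checks are not known to imply fast encoding, and a published claim
that they do was refuted in \cite{DDS}.

\paragraph{The Difficulty.}
A small encoding circuit suggests local checks, one for each gate. But a single
faulty gate violates one of these checks while possibly changing a constant
fraction of the word. A tester needs redundant checks \cite{BGKSV}, and the known
general methods for supplying them, PCPs of proximity, have unbounded overhead.

\subsection{Main Contributions}

We answer the question affirmatively.

\begin{thm}\label{TH:main}
For every $\veps\in(0,1)$ there are $q\in\mathbb N$ and $\delta,\mu>0$ with the
following property. For every large enough $N_*$, one can construct in time
polynomial in $N_*$ a linear code $C\subseteq\F_2^n$, of dimension between $N_*$
and $(1+\veps)N_*$, such that:
\begin{enumerate}
\item $C$ has rate at least $1-\veps$ and relative distance at least $\delta$;
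\item $C$ is $q$-query $\mu$-testable;
\item $C$ is systematically encoded by a circuit of $O_\veps(n)$ two-input XOR
gates and depth $O(\log n)$;
\item up to $\delta n$ errors can be corrected in time $O_\veps(n)$.
\end{enumerate}
One can take $q=3$ if the rate $1-\veps$ is replaced by a positive absolute
constant.
\end{thm}

The tester, the circuit and the tables used by the decoder are part of the output
of the construction. Decoding time is measured on a RAM with $O(\log n)$-bit
words.

\subsection{Conceptual and Methodological Contributions}

\paragraph{Descending a Tower.}
The tower paradigm of First and Kaufman \cite{FK22} pulls a fixed sheaf back
along a tower of coverings. Its expansion follows from local conditions and is
therefore uniform on all levels. They also push sheaves forward along coverings,
which turns the degree of a covering into the dimension of a sheaf. Their aim is
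to construct $2$-query LTCs, and they do not consider encoding. We combine these
two uses of coverings into a \emph{descent theorem} for systems of equations
(Theorem~\ref{TH:descent}). This is the main new ingredient.

\paragraph{Testing The Proofs.}
Gap amplification certifies a word using auxiliary proof bits, but it does not
certify the proof bits themselves. Viderman \cite{Vid13} overcomes this at a
polylogarithmic cost in rate. We overcome it at constant cost, by a sequence of
rapidly shrinking proofs, each certifying the earlier ones
(Section~\ref{sec:proof}).

\paragraph{What Is Borrowed.}
The complex and the local codes of Section~\ref{sec:sheaf} come from
\cite{DELLM,PK}, in the four-partite form of \cite{LZ} and the sheaf language of
\cite{FK24}. Proposition~\ref{PR:sheaf} is essentially known from these works and
\cite{DHLV}. Compressing repeatedly and then spreading the results is Spielman's
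scheme. Lemma~\ref{LM:spread} follows \cite{ABNNR,GI}, and Lemma~\ref{LM:gap} is
Dinur's gap amplification \cite{Din}. Commuting left and right actions are also
used to certify exact identities in \cite{GJ}, without compression. We prove
these three known statements because we need particular forms of them.

\section{Overview of The Main Results}

\subsection{Compressing Equations}

Let $G$ be a finite group with expanding generators, and let $x$ assign a binary
$m\times m$ matrix to every $g\in G$. We construct an operator $H$, made of left
translations, that compresses the row index to a constant size $\Delta$. An
operator $V$, made of right translations, does the same for the column index. They
commute, and neither annihilates a nonzero vector of small weight. The expansion
of a sheaf gives more: if $(y,z)$ is close to $(Hx,Vx)$ and $Vy=Hz$ holds
\emph{exactly}, then $(y,z)=(Hx^*,Vx^*)$ for some $x^*$ close to $x$.

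Suppose now that $x$ nearly satisfies an equation $Px=0$, where $P$ is made of
left translations and row operations. If $Pz=0$ exactly, then $Px^*$ is small and
is annihilated by $V$, so $Px^*=0$. Equations made of right translations and
column operations are handled by $H$. Thus exactness for $x$ is reduced to
exactness for the shorter vectors $y$ and $z$.

\subsection{Utilizing Coverings}

Compression uses up the matrix indices, and a covering supplies new ones. A
function $G\times Q\to\F_2^m$ pushes forward to a function on $G$ whose values
are $Q\times[m]$ matrices. Compressing it saves a factor of about $|Q|$, while
the number of unknowns grows by a factor of only $O(\log m)$. We repeat this
along the tower of groups $\SL_3(\Z/p_k\cdots p_{t-1})$, where $p_k$ is a prime
near $2^k$. A message of length $N$ produces $2^{-\Omega(k^2)}N$ bits at a deep
level $k$.

\subsection{From The Tower to a Tester}

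To verify level $k$, its checks must be tested to an accuracy of
$2^{-O(k^{3/2})}$. Gap amplification does this at a cost of $2^{O(k^{3/2})}$ per
bit, which is negligible compared with the shrinkage. It also merges the tests of
all deep levels into one. Adding the resulting proofs to the levels only changes
the constant in $O(k^{3/2})$. We may therefore repeat the process from a deeper
level, and this certifies the proofs too.

\subsection{Organization of The Paper}

Chapter~\ref{ch:found} constructs $H$ and $V$ from an expanding sheaf.
Chapter~\ref{ch:tower} proves the descent theorem and obtains a good code from the
tower. Chapter~\ref{ch:test} makes this code locally testable.

\chapter{Foundations}\label{ch:found}

\section{Preliminaries}

\subsection{Conventions}

We write $\F=\F_2$ and $[m]=\{1,\dots,m\}$. The Hamming weight of a vector $x$ is
$|x|$, and $\|x\|$ is this weight divided by the length of $x$. A matrix is
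\emph{$w$-sparse} if all its rows and columns have weight at most $w$. The letters
$K$ and $c$ denote large and small positive absolute constants, which may differ
between statements. Implied constants are absolute unless a subscript is shown.
Graphs may have loops and multiple edges, and eigenvalues are normalized by the
degree.

\subsection{Results from The Literature}

\begin{enumerate}[label=(F\arabic*)]
\item There is $d$ such that, for every $n$, one can construct in polynomial time
a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute
value at most $1/12$. (Add loops to the graphs of \cite[Lemma~2.1]{Din} and take a
power.)
\item If a function $f$ from a finite $\F$-vector space to $\F$ has relative
distance $\beta$ from the linear functions, then
$\Pr_{\xi,\zeta}[f(\xi)+f(\zeta)\ne f(\xi+\zeta)]\ge\beta$ \cite{BLR,BCHKS}.
\item There are $\delta_0,\kappa_0\in(0,\frac1{100}]$ and $d_0\in\mathbb N$ such
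that every large multiple $\Delta$ of $d_0$ admits a linear code
$C_0\subseteq\F^\Delta$, of rate at least $7/8$ and relative distance at least
$\delta_0$, with the following property. If the rows of
$w_1\in\F^{\Delta\times\Delta}$ and the columns of $w_2\in\F^{\Delta\times\Delta}$
lie in $C_0$, then some $w\in C_0\otimes C_0$ satisfies
\[
\kappa_0\Delta\bigl(\#\{\text{nonzero rows of }w_1-w\}
+\#\{\text{nonzero columns of }w_2-w\}\bigr)\le|w_1-w_2|.
\]
This is \cite[Lemma~5.1]{DELLM}, which builds on \cite{DSW}.
\item The group $\Gamma=\SL_3(\Z)$ surjects onto every $\SL_3(\Z/r)$. It has
property (T), so the Cayley graphs of its finite quotients with respect to a fixed
finite symmetric generating set have a uniform spectral gap
\cite[Chapter~3]{Lub}.
\end{enumerate}

Put $\lambda=\kappa_0\delta_0/100$. Add copies of the identity to the generators in
(F4) and take all products of a fixed large length. This gives a symmetric
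multiset $A$ in $\Gamma$ such that, in every finite quotient $G$, the nontrivial
eigenvalues of the Cayley graph lie in $[0,\lambda]$. Repeating the elements of
$A$, we may assume that $\Delta:=|A|$ is a large multiple of $4d_0$. If
$\phi,\psi:G\to[0,\infty)$ have supports of size at most $\lambda|G|$, then the
mixing lemma and the Cauchy--Schwarz inequality give
\begin{equation}\label{EQ:mix}
\sum_{g\in G,\,a\in A}\phi(g)\psi(ag)\le2\lambda\Delta\|\phi\|_2\|\psi\|_2,
\end{equation}
and likewise with $ga$ in place of $ag$.

Fix $C_0\subseteq\F^A$ as in (F3). By the Gilbert--Varshamov bound, there is a
linear code of length $\Delta/4$, rate at least $1/2$ and relative distance at
least $1/10$. Embedding $\F^A/C_0$ in it, we get a linear map
\[
M:\F^A\to\F^{\Delta/4}
\]
with kernel $C_0$, all of whose nonzero values have weight at least
$\delta_0\Delta$. The data $A,\Delta,C_0,M$ are now fixed, and $\Delta$ counts as
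an absolute constant.

\subsection{Spreading Maps}

\begin{lem}\label{LM:spread}
For all $n\ge1$ and $\nu\ge2$, there is a $\nu^{O(1)}$-sparse matrix
$E:\F^n\to\F^{n'}$, with $n\le n'\le\nu^{O(1)}n$, such that:
\begin{enumerate}
\item from any $y$ with $\|y-Ex\|\le1/16$, one can compute in time $O(n')$ a vector
$\hat x$ with $\|\hat x-x\|\le\|y-Ex\|/\nu$;
\item if $\|Ex\|\le1/16$, then $\|x\|\le\|Ex\|/\nu$.
\end{enumerate}
\end{lem}

We call $E$ a \emph{spreading map of gain $\nu$}.

\begin{proof}
By composing $\lceil\log_2\nu\rceil$ maps, it suffices to treat $\nu=2$. Place the
bits of $x$ on the graph of (F1). At each vertex, write the Hadamard encoding of
the $d$ neighboring bits. To decode, replace each block by a nearest Hadamard
codeword, and take a majority vote for each bit. The fraction $\beta$ of wrongly
decoded blocks is at most $4\|y-Ex\|\le1/4$. By Chebyshev's inequality, the
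fraction of vertices with at least half of their neighbors wrong is at most
$(1/12)^2\beta/(1/4)^2\le\|y-Ex\|/2$. This proves (i). The decoder maps $0$ to $0$,
which gives (ii).
\end{proof}

\section{An Expanding Sheaf}\label{sec:sheaf}

A sheaf $\calF$ on a square complex assigns an $\F$-vector space to each face, with
compatible linear restriction maps from each face to the faces containing it. An
$i$-cochain chooses an element of $\calF(x)$ for each $i$-face $x$. Its coboundary
assigns to an $(i+1)$-face the sum of the restrictions from its $i$-faces. We
denote the coboundary maps by $d_i$, and call the elements of $\ker d_1$ cocycles.

\begin{construction}
Let $G$ be a finite quotient of $\Gamma$. The complex $X_G$ has vertex set
$G\times\{0,1\}^2$. For each $a\in A$, a \emph{horizontal} edge labeled $a$ joins
$(g,0,j)$ to $(ag,1,j)$. For each $b\in A$, a \emph{vertical} edge labeled $b$ joins
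$(g,i,0)$ to $(gb,i,1)$. For each $(g,a,b)\in G\times A\times A$ there is a square
with vertices $(a^igb^j,i,j)$ and edges labeled $a$ and $b$.

The squares at a vertex form an $A\times A$ matrix. Its rows correspond to the
horizontal edges at the vertex and its columns to the vertical ones. Let $\calF_G$
assign $C_0\otimes C_0$ to vertices, $C_0$ to edges and $\F$ to squares, with
restriction given by taking rows, columns and entries.
\end{construction}

If $G'$ is a quotient of $G$, then $X_G\to X_{G'}$ is a covering, and $\calF_G$ is
the pullback of $\calF_{G'}$.

\begin{prp}\label{PR:sheaf}
Every cocycle $f$ of $\calF_G$ with $|\supp f|\le\lambda|G|/2$ equals $d_0f_0$ for
some $0$-cochain $f_0$ with $|\supp f_0|\le|\supp f|$.
\end{prp}

\begin{proof}
We use local minimality, as in \cite{KKL,EK,FK22}, and the counting argument of
\cite{DELLM}. As long as it decreases $|\supp f|$, add to $f$ the coboundary of a
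$0$-cochain supported at one vertex. This takes at most $|\supp f|$ steps, so it
suffices to show that it ends with $f=0$.

Suppose it ends with $S=\supp f\ne\emptyset$. Let $\deg(u)$ count the edges of $S$
at $u$, and let $Y$ be the set of vertices with $\deg(u)\ge\delta_0\Delta/4$. Then
$|Y|\le8|S|/(\delta_0\Delta)$.

For $e\in S$, let $\operatorname{par}(e)$ count the squares containing $e$ whose
edge opposite to $e$ is in $S$. Applying \eqref{EQ:mix} separately to the edges of
each direction and label gives
$\sum_{e\in S}\operatorname{par}(e)\le2\lambda\Delta|S|$. Hence at least half of the
edges $e\in S$ have $\operatorname{par}(e)\le\delta_0\Delta/2$. The word $f(e)$ is
nonzero on at least $\delta_0\Delta$ squares, and each of them contains another
edge of $S$, since $d_1f=0$. So
$\delta_0\Delta\le\operatorname{par}(e)+\deg(u)+\deg(u')$, where $u,u'$ are the ends
of $e$. It follows that at least half of the edges of $S$ meet $Y$, and
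$\sum_{u\in Y}\deg(u)\ge|S|/2$.

At a vertex $u$, the values of $f$ on the horizontal and vertical edges form
matrices $w_1$ and $w_2$ as in (F3). No $w\in\calF_G(u)$ decreases the support of
$f$, so $|w_1-w_2|\ge\kappa_0\Delta\deg(u)$. A square on which $w_1$ and $w_2$ differ
contains an edge $e'\in S$ avoiding $u$. Such a square is determined by $e'$ and
the edge of the square that joins $u$ to $e'$. Summing over $u\in Y$ gives
\[
\frac{\kappa_0\Delta|S|}2\le\sum_{u\in Y}\ \sum_{\text{edges }uu'}\deg(u')
\le4\lambda\Delta\|1_Y\|_2\|{\deg}\|_2\le4\lambda\Delta\sqrt{32/\delta_0}\,|S|.
\]
The second inequality applies \eqref{EQ:mix} to each pair of adjacent vertex
classes, and the third uses $\|{\deg}\|_2^2\le4\Delta|S|$. This contradicts the
choice of $\lambda$.
\end{proof}

\section{Compression Operators Arising from The Sheaf}

Let $G$ be a finite quotient of $\Gamma$. For an array $x\in\F^{G\times I\times J}$
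and $a\in\Gamma$, put
\[
(L_ax)(g,i,j)=x(ag,i,j),\qquad(R_ax)(g,i,j)=x(ga,i,j).
\]
A \emph{left operator} from $I$ to $I'$ is a sum of maps $BL_a$, where the matrix
$B:\F^I\to\F^{I'}$ acts on the index $i$. It is defined for every $J$. A \emph{right
operator} from $J$ to $J'$ is a sum of maps $BR_a$, where $B$ acts on the index $j$.
Every left operator commutes with every right operator.

\begin{thm}\label{TH:compress}
Let $m=2^s\Delta$ with $s\ge1$, and put $\tau=|G|/m^K$. There are a left operator $H$
and a right operator $V$, both from $[m]$ to $[\Delta]$, such that:
\begin{enumerate}
\item If $x\in\F^{G\times[m]\times[m]}$ and $|x|\le\tau$, then $|Hx|\ge|x|$ and
$|Vx|\ge|x|$. Moreover, $x$ can be computed from $Hx$ in time $O(m^2|G|)$.
\item If $y\in\F^{G\times[\Delta]\times[m]}$ and $z\in\F^{G\times[m]\times[\Delta]}$
satisfy $Vy=Hz$ and $|y|,|z|\le\tau$, then there is $x$ with $Hx=y$, $Vx=z$ and
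$|x|\le|y|$.
\item Each of $H$ and $V$ is a composition of $s$ operators that are $O(1)$-sparse.
Each factor is a sum of at most $\Delta+1$ terms $BL_a$, respectively $BR_a$, with
$a\in A\cup\{1\}$.
\end{enumerate}
\end{thm}

We first compress by a factor of $2$. Define
$h,v:\F^{G\times A}\to(\F^{\Delta/4})^{G\times\{0,1\}}$ by
\[
(hx)(g,i)=M\bigl(x(a^{-i}g,a)\bigr)_{a\in A},\qquad
(vx)(g,j)=M\bigl(x(gb^{-j},b)\bigr)_{b\in A}.
\]
We regard $h$ as a left operator and $v$ as a right operator, from $A$ to
$[\Delta/2]$.

\begin{lem}\label{LM:one-dim}
If $x\in\F^{G\times A}$ and $|x|\le c|G|$, then $|hx|\ge|x|$, and $x$ can be computed
from $hx$ in time $O(|G|)$. The same holds for $v$.
\end{lem}

\begin{proof}
View $(g,a)$ as an edge from $(g,0)$ to $(ag,1)$ in a bipartite graph. Then $hx$
lists the syndromes, under $M$, of the views of $x$ at the vertices. Let $Y$ be the
set of vertices meeting $\supp x$. By \eqref{EQ:mix}, $|x|\le\lambda\Delta|Y|$. A
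vertex of $Y$ with zero syndrome meets at least $\delta_0\Delta$ edges of $\supp x$,
so there are at most $2|x|/(\delta_0\Delta)\le|Y|/2$ such vertices. Hence
$|hx|\ge\delta_0\Delta|Y|/2\ge|x|$.

To compute $x$, use Z\'emor's algorithm \cite{Zem}. Start from $\hat x=0$ and treat
the two sides in alternate rounds. At each vertex of the current side, add to
$\hat x$ a lightest local word having the same syndrome as $x-\hat x$. Let $Y_r$ be
the set of vertices of that side that meet $\supp(x-\hat x)$ after round $r$. Each
of them met at least $\delta_0\Delta/2$ edges of $\supp(x-\hat x)$ before the round.
Thus $|Y_1|=O(|x|)$, and every vertex of $Y_{r+1}$ has at least $\delta_0\Delta/2$
edges to $Y_r$. In particular $|Y_{r+1}|\le2|Y_r|/\delta_0$. For small $c$,
\eqref{EQ:mix} therefore applies inductively and gives
$|Y_{r+1}|\le(4\lambda/\delta_0)^2|Y_r|\le|Y_r|/2$. After two rounds, only neighbors
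of vertices changed in the preceding round need to be visited. Vertices changed in
round $r+1$ are adjacent to $Y_r$, so the total time is $O(|G|)$.
\end{proof}

\begin{lem}\label{LM:two-dim}
Let $y\in\F^{G\times[\Delta/2]\times A}$ and $z\in\F^{G\times A\times[\Delta/2]}$
satisfy $vy=hz$ and $|y|,|z|\le c|G|$. Then there is $x\in\F^{G\times A\times A}$ with
$hx=y$, $vx=z$ and $|x|\le|y|$.
\end{lem}

\begin{proof}
An array $x\in\F^{G\times A\times A}$ is a function on the squares of $X_G$. Its
syndromes at the vertical edges form $hx$, and those at the horizontal edges form
$vx$. Accordingly, $(y,z)$ assigns a vector of $\F^{\Delta/4}$ to every edge.

These vectors lie in $\im M$. Indeed, let $\Pi$ be a projection of $\F^{\Delta/4}$
with kernel $\im M$, applied blockwise as a left operator. Then $v\Pi y=\Pi hz=0$
and $|\Pi y|=O(|y|)$, so $\Pi y=0$ by Lemma~\ref{LM:one-dim}. The argument for $z$ is
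symmetric.

The edges at a vertex $u$ thus give $y_u\in\im M\otimes\F^A$ and
$z_u\in\F^A\otimes\im M$. The equation $vy=hz$ says that
$(1\otimes M)y_u=(M\otimes1)z_u$. By splitting $\F^A\cong C_0\oplus\im M$, we find
$x_u\in\F^A\otimes\F^A$ with $(M\otimes1)x_u=y_u$ and $(1\otimes M)x_u=z_u$. Choose
$x_u=0$ when $y_u$ and $z_u$ vanish.

For an edge $e$ with ends $u,u'$, put $f(e)=x_u|_e+x_{u'}|_e$. The two summands have
the same syndrome, so $f(e)\in C_0$. Each corner of a square contributes twice to
$d_1f$, so $f$ is a cocycle. Its support has size $O(|y|+|z|)$. Write $f=d_0f_0$ as in
Proposition~\ref{PR:sheaf}. The matrices $x_u+f_0(u)$ agree along all edges, so they
are the views of one function $x$ on the squares. Since $f_0(u)\in C_0\otimes C_0$, we
have $hx=y$ and $vx=z$. Finally $|x|=O(|y|+|z|)$, so Lemma~\ref{LM:one-dim} applies to
each slice of $x$ when $c$ is small, and gives $|x|\le|y|$.
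\end{proof}

\begin{proof}[Proof of Theorem~\ref{TH:compress}]
Identify $[m/2^{i-1}]$ with $A\times[2^{s-i+1}]$. Let $h_i$ and $v_i$ be the operators
from $[m/2^{i-1}]$ to $[m/2^i]$ that apply $h$ and $v$ to each slice. Put
$H=h_s\cdots h_1$ and $V=v_s\cdots v_1$. Then (iii) holds, and all partial products
are $m^{O(1)}$-sparse. For large $K$, they therefore map vectors of weight at most
$\tau$ into the range of the two lemmas. Applying Lemma~\ref{LM:one-dim} repeatedly,
slice by slice, gives (i).

For (ii), put $x_{s,j}=v_j\cdots v_1y$ and $x_{i,s}=h_i\cdots h_1z$ for
$0\le i,j\le s$. The two definitions of $x_{s,s}$ agree. Construct $x_{i,j}$ for
$i,j<s$ in decreasing order of $i+j$. Given that
$v_{j+1}x_{i+1,j}=x_{i+1,j+1}=h_{i+1}x_{i,j+1}$, Lemma~\ref{LM:two-dim} on each slice
yields $x_{i,j}$ with
\[
h_{i+1}x_{i,j}=x_{i+1,j},\qquad v_{j+1}x_{i,j}=x_{i,j+1},\qquad
|x_{i,j}|\le|x_{i+1,j}|.
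\]
The weights do not grow, so the lemma remains applicable. Take $x=x_{0,0}$.
\end{proof}

\chapter{Descending The Tower}\label{ch:tower}

\section{Descent of Equations Along a Covering}

\begin{dfn}
Let $G$ be a finite quotient of $\Gamma$. A \emph{$G$-system} $\Phi$ of rank $m$ and
size $\sigma$ has at most $\sigma$ unknowns $x_i:G\to\F^m$ and at most $\sigma$
equations, each of one of the forms
\[
x_i+x_j+x_l=0,\qquad x_i=Bx_j,\qquad x_i=L_ax_j,\qquad x_i=R_ax_j.
\]
Here $a\in A$, the matrix $B\in\F^{m\times m}$ acts pointwise, and indices may
coincide. For an assignment $x=(x_i)_i$, the vector $\Phi x$ lists the differences
between the two sides of all the equations.
\end{dfn}

\begin{thm}[Descent]\label{TH:descent}
Let $G\times Q$ be a finite quotient of $\Gamma$. Let $m=2^s\Delta\ge|Q|$ with
$s\ge1$, let $m'\ge\Delta m$, and put $\tau'=|G|/m^{K}$. For every
$(G\times Q)$-system $\Phi$ of rank $m$ and size $\sigma$, there are a $G$-system
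$\Phi'$ of rank $m'$ and size $O(\sigma\log m)$ and a linear map $D$, from assignments
for $\Phi$ to assignments for $\Phi'$, such that:
\begin{enumerate}
\item If $\Phi x=0$, then $\Phi'Dx=0$.
\item If $\Phi'x'=0$ and $|\Phi x|+|Dx-x'|\le\tau'$, then there is $x^*$ with
\[
\Phi x^*=0,\qquad Dx^*=x',\qquad|x-x^*|\le|Dx-x'|.
\]
\item Any $x$ with $|x|\le\tau'$ can be computed from $Dx$ in time
$O(\sigma m^2|G|)$.
\item The rows of $D$ have weight at most $m^{O(1)}$, and its columns at most
$\sigma m^{O(1)}$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: Pushing forward.}
Regard each unknown as an array in $\F^{G\times Q\times[m]}$. This is the pushforward
along $X_{G\times Q}\to X_G$. Over $G$, a pointwise matrix $B$ is a right operator. A
left translation of $G\times Q$ is a left translation of $G$ combined with a
permutation of the index in $Q$, so it is a left operator. A right translation of
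$G\times Q$ is the composition of a permutation of the index in $Q$, which is a left
operator, and a right translation of $G$. We split each equation $x_i=R_ax_j$ in two
accordingly, using a new unknown for the permuted copy of $x_j$.

Next, embed $Q$ in $[m]$ and extend the arrays and operators by zero. For each
unknown add the equation $x_i=\Pi x_i$, where the left operator $\Pi$ is the
projection onto the indices in $Q$.

We now have $O(\sigma)$ unknowns in $\F^{G\times[m]\times[m]}$ and $O(\sigma)$ equations
$\sum_iP_ix_i=0$. Each equation has at most three terms, with $m$-sparse operators
that are either all left or all right. We call it a left or right equation
accordingly, making an arbitrary choice if it is both. An assignment $x$ for $\Phi$
extends to these unknowns by padding and copying. This preserves the total weight of
the residuals, and it is a bijection on solutions.

\emph{Step 2: The new system.}
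For each $x_i$, take unknowns $y_i\in\F^{G\times[\Delta]\times[m]}$ and
$z_i\in\F^{G\times[m]\times[\Delta]}$. Impose
\begin{equation}\label{EQ:new}
Vy_i=Hz_i,\qquad
\sum_iP_iz_i=0\ \text{ for left equations},\qquad
\sum_iP_iy_i=0\ \text{ for right equations}.
\end{equation}
To write this as a $G$-system, evaluate the expressions in \eqref{EQ:new} one
translation, pointwise map or addition at a time. Give each intermediate value an
auxiliary unknown and a defining equation. By Theorem~\ref{TH:compress}(iii),
$O(\sigma\log m)$ steps suffice. Every array involved has at most $\Delta m$ entries
over each $g\in G$. Index these by a subset of $[m']$, and force the other entries to
vanish by an equation $x=Bx$. This defines $\Phi'$.

Define $Dx$ by setting $y_i=Hx_i$ and $z_i=Vx_i$ and evaluating the auxiliary
unknowns. Then (i) holds because left and right operators commute. Parts (iii) and
(iv) follow from Theorem~\ref{TH:compress}(i) and~(iii).

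\emph{Step 3: Lifting solutions.}
Take $K$ so large that $(3m+1)\tau'\le\tau$. Let $x,x'$ be as in (ii), and let
$y_i,z_i$ be the components of $x'$. The vectors $y_i-Hx_i$ and $z_i-Vx_i$ have weight
at most $\tau'$, and $V(y_i-Hx_i)=H(z_i-Vx_i)$. Theorem~\ref{TH:compress}(ii) therefore
gives $x_i^*$ with
\[
Hx_i^*=y_i,\qquad Vx_i^*=z_i,\qquad|x_i^*-x_i|\le|y_i-Hx_i|.
\]
The residual $r=\sum_iP_ix_i^*$ of any equation has weight at most
$|\Phi x|+3m\tau'\le\tau$. For a left equation, $Vr=\sum_iP_iz_i=0$. For a right
equation, $Hr=\sum_iP_iy_i=0$. In both cases $r=0$, by Theorem~\ref{TH:compress}(i).
Hence $(x_i^*)_i$ is the extension of a solution $x^*$ of $\Phi$. The auxiliary
components of the solution $x'$ are determined by the $y_i$ and $z_i$, so $Dx^*=x'$.
Finally, $|x-x^*|\le\sum_i|y_i-Hx_i|\le|Dx-x'|$.
\end{proof}

\section{Layered Codes}

\subsection{The Tower}

Fix integers $10\le k_0<t$ and distinct primes $p_{k_0},\dots,p_{t-1}$ with
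$2^k<p_k<8^k$. For $k_0\le k\le t$, put
\[
G_k=\SL_3(\Z/p_k\cdots p_{t-1}),\qquad n_k=|G_k|.
\]
Then $n_t=1$. For $k<t$ we have $G_k=G_{k+1}\times\SL_3(\Z/p_k)$, and so
$2^k\le n_k/n_{k+1}\le2^{24k}$.

Given an \emph{exponent} $\alpha\ge24$, write $w_k=2^{\alpha k^{3/2}}$. We use freely
that $2^k\le w_k\le w_{k+1}\le w_k^2$ and $n_k/n_{k+1}\le w_k$. Also, for every $K\ge1$,
\begin{equation}\label{EQ:decay}
\frac{w_{k+1}^Kn_{k+1}}{w_k^Kn_k}\le2^{2K\alpha\sqrt k-k}\le2^{-k/2}
\qquad\text{when }k\ge16K^2\alpha^2 .
\end{equation}
Implied constants never depend on $\alpha$.

\begin{dfn}
A \emph{layered code} $\calC$ of exponent $\alpha$ is given by the following data. Its
words are tuples $x=(x_{k_0},\dots,x_t)$ of binary vectors, where the \emph{level}
$x_k$ has a fixed length between $n_k$ and $w_kn_k$. For each $k$ there is a
$w_k$-sparse matrix $P_k$ with at most $w_kn_k$ rows, the \emph{checks of level $k$}.
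They involve only $x_k$ and, if $k<t$, $x_{k+1}$. The codewords are the words
satisfying all the checks. Writing
\[
\dft_k(x)=\sum_{l\ge k}w_l\frac{|P_lx|}{n_l},
\]
we require:
\begin{itemize}
\item[\rm(L)] If $\dft_{k_0}(x)<1$, then there is a codeword $x^*$ with
$|x_k-x_k^*|\le n_k\dft_k(x)$ for all $k$.
\end{itemize}
\end{dfn}

A layered code of exponent $\alpha$ is also a layered code of every larger exponent.

\begin{construction}
Fix an absolute integer $r_0\ge24$ with $2^{r_0}\ge\Delta$, and put
$m_k=2^{r_0k}\Delta$. Let $\Phi_{k_0}$ be the $G_{k_0}$-system of rank $m_{k_0}$ with
one unknown and no equations. Applying Theorem~\ref{TH:descent} repeatedly gives
$G_k$-systems $\Phi_k$ of rank $m_k$, and maps $D_k$ from assignments for $\Phi_k$ to
assignments for $\Phi_{k+1}$. Let $\calC_*$ be the code whose $k$-th level is an
assignment for $\Phi_k$, with checks
\[
P_kx=(\Phi_kx_k,\ D_kx_k-x_{k+1})\quad(k<t),\qquad P_tx=\Phi_tx_t.
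\]
\end{construction}

By Theorem~\ref{TH:descent}(i), every \emph{message} $x_{k_0}$ extends to a unique
codeword. So $\calC_*$ has dimension
\[
N=m_{k_0}n_{k_0}.
\]

\begin{prp}\label{PR:tower}
There is an absolute integer $\alpha_0$ such that $\calC_*$ is a layered code of
exponent $\alpha_0$. With this exponent:
\begin{enumerate}
\item for $k<t$, any $e$ with $|e|\le n_k/w_k$ can be computed from $D_ke$ in time
$O(w_kn_k)$;
\item $\calC_*$ is encoded by a circuit of size $\sum_kw_k^2n_k$ and depth $O(t^2)$;
\item if $k_0$ is large in terms of $\veps\in(0,1)$, then $\calC_*$ has length at most
$(1+\veps/2)N$.
\end{enumerate}
\end{prp}

\begin{proof}
The system $\Phi_k$ has size $\sigma_k$, where $\sigma_{k_0}=1$ and
$\sigma_{k+1}=Kk\sigma_k$. Thus $\sigma_k\le2^{O(k\log k)}$ and $m_k=2^{O(k)}$. For a
large $\alpha_0$, the required bounds on lengths and sparsity follow, and $n_k/w_k$ is
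at most the threshold $\tau'$ for $D_k$. This gives (i). It also gives (ii), since the
rows of $D_k$ have weight $2^{O(k)}$. Level $k$ has length at most $\sigma_km_kn_k$,
and consecutive bounds have ratio $O(k2^{-k})$. This gives (iii).

To prove (L), let $\dft_{k_0}(x)<1$ and put $b_k=\sum_{l\ge k}|P_lx|$. Then
$b_k\le(n_k/w_k)\dft_k(x)<n_k/w_k$. In particular $b_t=0$, and we set $x_t^*=x_t$.
Suppose that $x_{k+1}^*$ solves $\Phi_{k+1}$ and $|x_{k+1}-x_{k+1}^*|\le b_{k+1}$. Then
\[
|\Phi_kx_k|+|D_kx_k-x_{k+1}^*|\le b_k\le\tau'.
\]
Theorem~\ref{TH:descent}(ii) gives a solution $x_k^*$ of $\Phi_k$ with
$D_kx_k^*=x_{k+1}^*$ and $|x_k-x_k^*|\le b_k$. Decreasing induction on $k$ completes
the proof.
\end{proof}

\subsection{Extending a Layered Code}

All further coordinates will be added by means of the next lemma.

\begin{lem}\label{LM:extend}
Let $\calC$ be a layered code of exponent $\alpha$, and let $k_0\le j\le t$. Suppose
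that vectors $u_j,\dots,u_t$ are attached to each codeword $x$ by a linear recursion
\begin{equation}\label{EQ:rec}
u_k=\phi_k(x_k,x_{k+1})+\psi_ku_{k+1},
\end{equation}
where $x_{t+1}$ and $u_{t+1}$ are empty. Suppose that there are numbers $N_k$ with
$n_k\le N_k\le w_k^{O(1)}n_k$ such that $u_k$ has length at most $N_k$, the matrix
$\phi_k$ is $w_k^{O(1)}$-sparse, and $\psi_k$ has rows of weight $O(1)$ and columns of
weight $O(N_k/N_{k+1})$. Then there is a layered code $\calC'$ of exponent
$O(\alpha)$, with checks $P_k'$, such that:
\begin{enumerate}
\item For $k<j$, level $k$ and its checks are unchanged. For $k\ge j$, level $k$
consists of $x_k$, $u_k$ and auxiliary bits, and its checks have weight at most $3$.
\item For $k\ge j$, every word $y$ for $\calC'$, with parts $x$ and $u$, satisfies
\[
|P_kx|+|u_k-\phi_k(x_k,x_{k+1})-\psi_ku_{k+1}|\le|P_k'y|.
\]
\item Forgetting the new coordinates is a bijection $\calC'\to\calC$. Its inverse is
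computed by a circuit of depth $O(\alpha t^{3/2})$. The numbers of gates and of new
coordinates are at most $\sum_{k\ge j}w_k^{O(1)}n_k$.
\end{enumerate}
\end{lem}

We call $\calC'$ an \emph{extension of $\calC$ from level $j$}.

\begin{proof}
For $k\ge j$, add the equations \eqref{EQ:rec} to the checks of level $k$. Replace each
check $\xi_1+\dots+\xi_r=0$ of that level with $r>3$ by the chain
\[
s_1=\xi_1,\qquad s_i=s_{i-1}+\xi_i\quad(2\le i\le r),\qquad s_r=0,
\]
where the partial sums $s_i$ are new bits of level $k$. If the old check fails, so
does a check of its chain. This gives (i), (ii) and the bounds on lengths and
sparsity. For (iii), compute all the $\phi_k$ in parallel, run the recursion in depth
$O(t)$, and compute each partial sum by its own balanced tree.

It remains to prove (L) with exponent $K\alpha$ for a large $K$. Let $y$ satisfy the
hypothesis of (L) for that exponent. By (ii), $\dft_{k_0}(x)<1$. Take the codeword
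$x^*$ given by (L) for $\calC$, and extend it to $y^*\in\calC'$. The numbers
$e_k=|u_k-u_k^*|/N_k$ satisfy
\[
e_k\le\frac{|P_k'y|}{n_k}+w_k^{O(1)}\dft_k(x)+O(e_{k+1}),\qquad e_{t+1}=0.
\]
Unroll this recursion and use (ii). Since $w_l$ increases with $l$ and
$l\,2^{O(l)}\le w_l^{O(1)}$, we get
\[
|u_k-u_k^*|\le n_k\sum_{l\ge k}w_l^{O(1)}\frac{|P_l'y|}{n_l}.
\]
A partial sum differs between $y$ and $y^*$ only if one of its summands differs or a
check of its chain fails. So the number of such bits in level $k$ obeys a bound of the
same form, as does $|x_k-x_k^*|$. This proves (L) for large $K$.
\end{proof}

\subsection{Distance and Decoding}

\begin{prp}\label{PR:distance}
Let $\max\{k_0,K\alpha_0^2\}\le j\le t$. There are an extension $\calC_0$ of $\calC_*$
from level $j$ and a number $\delta_1\in(0,1)$, depending only on $k_0$ and $j$, with
the following property. The message of a codeword can be computed in time
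$O_{k_0}(N)$ from any word that differs from it in at most $\delta_1N$ coordinates of
the levels $k\le j$. In particular, distinct codewords differ in more than $\delta_1N$
of these coordinates.
\end{prp}

\begin{proof}
Let $E_k$ be a spreading map of gain $w_k^3$ on level $k$. Choose $K_1$ so that
$E_kx_k$ has length at most $\ell_k:=\lceil w_k^{K_1}\rceil n_k$. Define
\[
u_k=E\bigl(\operatorname{rep}(E_kx_k),\operatorname{rep}(u_{k+1})\bigr)
\qquad(j\le k\le t).
\]
Here $E$ is a spreading map of gain $8$, and $\operatorname{rep}$ repeats a vector
cyclically to length $\ell_k$; for $k=t$ the second block is zero. The length $N_k$ of
$u_k$ is $\Theta(\ell_k)$. By \eqref{EQ:decay}, $N_{k+1}\le\ell_k$, so the definition
makes sense. Lemma~\ref{LM:extend} applies and gives $\calC_0$.

Suppose that at most $n_j/w_j$ coordinates of the levels $k\le j$ are wrong. Then $u_j$
is known with relative error at most $1/16$. If $u_k$ is known to this accuracy, then
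Lemma~\ref{LM:spread} gives each of the two repeated blocks with relative error at
most $1/64$. Majority votes then give $E_kx_k$ and $u_{k+1}$ with relative error at
most $1/16$. Decoding $E_k$, we obtain $\hat x_k$ with $|\hat x_k-x_k|\le n_k/w_k$ for
every $k\ge j$. For $k<j$, the received word itself provides such an $\hat x_k$.

Since $n_t=1$, we have $\hat x_t=x_t$. Once $x_{k+1}$ is known, so is
$D_k(\hat x_k-x_k)=D_k\hat x_k-x_{k+1}$, and Proposition~\ref{PR:tower}(i) gives $x_k$.
The total time is $\sum_kw_k^{O(1)}n_k=O_{k_0}(N)$, by \eqref{EQ:decay}. Finally,
$n_j/(w_jN)$ is bounded below in terms of $k_0$ and $j$.
\end{proof}

\chapter{From Layered Codes to Locally Testable Codes}\label{ch:test}

\section{Gap Amplification for Linear Tests}

A \emph{test} $T$ is a nonempty list of $|T|$ homogeneous linear equations over $\F$,
each in at most three variables. The variables form an \emph{input} $z$ and a
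\emph{proof} $\pi$. The input consists of one or two blocks, each of length at most
$|T|$. The distance between two inputs is the sum of the relative distances of their
blocks. Let $\rej_T(z,\pi)$ be the fraction of equations that fail. The \emph{load} of
a variable is the number of equations mentioning it, plus $|T|/n$ if it lies in an
input block of length $n$.

Let $\omega$ be a $1$-Lipschitz function from inputs to $[0,1]$. We say that $T$
\emph{enforces $\omega$ with soundness $\rho$} if $\rej_T(z,\pi)\ge\rho\,\omega(z)$ for
all $z$ and $\pi$.

\begin{lem}\label{LM:gap}
There are absolute constants $K,c_0>0$ as follows. From a test $T$ one can construct a
test $T'$ with the same input, and a linear map $\phi$, such that:
\begin{enumerate}
\item If $(z,\pi)$ satisfies $T$, then $(z,\phi(z,\pi))$ satisfies $T'$.
\item If $T$ enforces $\omega$ with soundness $\rho>0$, then $T'$ enforces $\omega$ with
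soundness $\min\{2\rho,c_0\}$.
\item We have $|T|\le|T'|\le K|T|$, and the proof of $T'$ has length at most $|T'|$. In
$T'$, proof variables have load at most $K$, and variables in an input block of length
$n$ have load at most $K|T'|/n$.
\item The rows of $\phi$ have weight at most $K$. The column of a variable has weight
at most $K$ times its load in $T$.
\end{enumerate}
\end{lem}

After $r$ successive applications, (iv) holds for the composite map with $2^{O(r)}$ in
place of $K$. The proof follows \cite{Din}, with walks of random length as in
\cite{RS}. Gap amplification for linear codes with proofs appears in \cite{Mei,Vid13}.

\begin{proof}
\emph{Step 1: A graph.}
Take one vertex for each equation, and $\lceil|T|/n\rceil$ \emph{input vertices} for
each variable in an input block of length $n$. There are at most $5|T|$ vertices. A
\emph{label} of an equation is a satisfying assignment of its variables. A label of an
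input vertex is a value of its variable. So the labels of a vertex form a vector space
with at most $8$ elements.

For each variable, place the graph of (F1) on the vertices mentioning it, and let its
edges require agreement on that variable. Add loops to make the degree $3d$, and then
add the graph of (F1) on all the vertices. These added edges carry no requirement. The
result is $4d$-regular, and its nontrivial eigenvalues have absolute value at most
$4/5$.

Suppose that a labeling violates a $\gamma$-fraction of the directed edges. Let
$(\hat z,\hat\pi)$ give each variable its majority value. By the edge expansion of the
graphs of (F1), the labeling disagrees with $(\hat z,\hat\pi)$ on an
$O(\gamma)$-fraction of the vertices. In particular,
$\rej_T(\hat z,\hat\pi)=O(\gamma)$.

\emph{Step 2: The new test.}
Let $\ell$ be a constant chosen below. For a vertex $v$, let $W_v$ be the direct sum of
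the label spaces of the vertices within distance $2\ell$ of $v$. The new proof contains
a table $f_v:W_v^*\to\F$ for each $v$. The honest table is evaluation at the true
labels. To \emph{read} $f_v$ at $\xi$ means to compute $f_v(\zeta)+f_v(\xi+\zeta)$ for a
random $\zeta$. Perform one of the following, each with probability $1/3$.
\begin{enumerate}[label=(\alph*)]
\item Apply the test of (F2) to $f_v$ for a random $v$.
\item Choose $r\in[2\ell]$ and a walk $v_0,\dots,v_r$ uniformly at random. The
requirement of its $i$-th edge equates a functional $\xi_i$ of the label of $v_{i-1}$
with a functional $\xi_i'$ of the label of $v_i$; both are $0$ if there is no
requirement. Choose a random $I\subseteq[r]$. Check that reading $f_{v_0}$ at
$\sum_{i\in I}\xi_i$ agrees with reading $f_{v_r}$ at $\sum_{i\in I}\xi_i'$.
\item From a random vertex $u$, take a random walk whose length is uniform in
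$\{0,\dots,\ell-1\}$, ending at $v$. If $u$ is an input vertex, compare its variable in
$z$ with the label of $u$ read from $f_v$. Otherwise accept.
\end{enumerate}
After the first vertex is chosen, there are $O_\ell(1)$ outcomes, with probabilities
having a common denominator $O_\ell(1)$. So this procedure is described by a list of
$O_\ell(|T|)$ equations. Split each equation in four variables into two, using a new
proof bit. This loses a factor of at most $2$ in the rejection probability. Repeating
the list $O_\ell(1)$ times gives $T'$. Each honest bit is a sum of $O_\ell(1)$ variables
mentioned near the corresponding vertex, and this defines $\phi$. Parts (i), (iii) and
(iv) follow once $\ell$ is fixed.

\emph{Step 3: Soundness.}
The implied constants in this step do not depend on $\ell$. Fix an input $z$ and a
proof for $T'$, with rejection probability $\eta$. Let $o_v\in W_v$ define a linear
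function nearest to $f_v$, at relative distance $\beta_v$. By (a),
$\mathbb E_v\beta_v=O(\eta)$. A reading of $f_v$ differs from the value at $o_v$ with
probability at most $2\beta_v$. The ends of all our walks are uniformly distributed.
Hence, by (b), the probability that for some $i$ the labels $o_{v_0}(v_{i-1})$ and
$o_{v_r}(v_i)$ violate the $i$-th edge is $O(\eta)$.

Let $o^*(u)$ be the most likely value of $o_v(u)$, where $v$ is chosen from $u$ as in
(c). This value has probability at least $1/8$. Let $\gamma$ be the fraction of directed
edges violated by $o^*$. For the walk in (b), let $Z$ count the $i$ for which $o^*$
violates the $i$-th edge. Let $Z'\le Z$ count those for which, in addition,
$o_{v_0}(v_{i-1})=o^*(v_{i-1})$ and $o_{v_r}(v_i)=o^*(v_i)$. By the previous paragraph,
$\Pr[Z'>0]=O(\eta)$.

Given the $i$-th edge, the two remaining parts of the walk are independent. Summing
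over the pairs $(r,i)$ with $i-1,\,r-i\in\{0,\dots,\ell-1\}$ gives
$\mathbb EZ'\ge\frac1{2\ell}\cdot\frac{\ell^2\gamma}{64}$. By the eigenvalue bound, the
edges numbered $i<i'$ are both violated with probability at most
$\gamma(\gamma+(4/5)^{i'-i-1})$. So $\mathbb EZ^2=O(\ell\gamma(1+\ell\gamma))$, and if
$\gamma>0$ then
\[
\Pr[Z'>0]\ge\frac{(\mathbb EZ')^2}{\mathbb EZ^2}=\Omega(\min\{\ell\gamma,1\}).
\]
Thus either $\eta=\Omega(1)$, which suffices because $\omega\le1$, or
$\gamma=O(\eta/\ell)$.

In the latter case, let $(\hat z,\hat\pi)$ be obtained from $o^*$ as in Step 1. By (c),
the input vertices at which $o^*$ disagrees with $z$ form an $O(\eta)$-fraction of all
vertices. The input vertices of each block form at least a fifth of all vertices, and
are divided evenly among its variables. So $\dist(z,\hat z)=O(\eta+\gamma)=O(\eta)$, and
\[
\omega(z)\le\dist(z,\hat z)+\frac{\rej_T(\hat z,\hat\pi)}\rho
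\le K_1\eta+\frac{K_1\eta}{\ell\rho}
\]
for an absolute $K_1$. Taking $\ell\ge4K_1$ gives
$\eta\ge\min\{1/(2K_1),2\rho\}\,\omega(z)$.
\end{proof}

\section{One Test for All The Deep Levels}

\begin{thm}\label{TH:deep}
Let $\calC$ be a layered code of exponent $\alpha$, and let
$\max\{k_0+1,K\alpha^2\}\le j\le t$. There are an extension $\calC'$ of $\calC$ from
level $j$, and a test $T$ on the coordinates of level $j$ of $\calC'$, such that:
\begin{enumerate}
\item Every codeword of $\calC'$ satisfies $T$.
\item Let $y$ be a word for $\calC'$, and put
$\eta=\rej_T(y)+\sum_{k\le j}|P_k'y|/n_k$. If $w_j^K\eta<1$, then there is $y^*\in\calC'$
with $|y_k-y_k^*|\le w_j^K\eta\,n_k$ for all $k<j$.
\end{enumerate}
\end{thm}

\begin{proof}
For $j\le k\le t$, let $E_k$ be a spreading map of gain $w_k^3$ on level $k$. That
level has length at most $w_kn_k$, so by Lemma~\ref{LM:spread}(ii),
\begin{equation}\label{EQ:close}
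\|E_ke\|\le\tfrac1{16}\quad\Longrightarrow\quad|e|\le\|E_ke\|\,n_k/w_k^2 .
\end{equation}
Define $1$-Lipschitz functions
\begin{align*}
\omega_k'(z,z')&=\min\Bigl\{1,\ \min_{x_k,x_{k+1}}\bigl(\|z-E_kx_k\|
+\|z'-E_{k+1}x_{k+1}\|+w_k|P_kx|/n_k\bigr)\Bigr\},\\
\omega_k(z)&=\min\Bigl\{1,\ \min_{x_k,\dots,x_t}\bigl(\|z-E_kx_k\|
+\dft_k(x)\bigr)\Bigr\}.
\end{align*}
For $k=t$ the block $z'$ is omitted, so $\omega_t'=\omega_t$. For a codeword $x$, the
\emph{honest} inputs are $z=E_kx_k$ and $z'=E_{k+1}x_{k+1}$.

\emph{Step 1: A test for one level.}
Consider the equations $z=E_kx_k$, $z'=E_{k+1}x_{k+1}$ and $P_kx=0$, broken into chains
of partial sums. They form a test with input $(z,z')$, with at most $w_k^{O(1)}n_k$
equations and with loads at most $w_k^{O(1)}$. Every assignment violates at least
$(n_k/w_k)\,\omega_k'(z,z')$ equations. So this test enforces $\omega_k'$ with soundness
$w_k^{-O(1)}$. Applying Lemma~\ref{LM:gap} $O(\log w_k)$ times gives a test $S_k$
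enforcing $\omega_k'$ with soundness $c_0$. By repeating its equations, we arrange that
\[
\ell_k\le|S_k|\le2\ell_k,\qquad\ell_k=w_k^{K_1}n_k,
\]
for an absolute $K_1$. The loads in $S_k$ are at most $w_k^{O(1)}$. Its honest proof is
a $w_k^{O(1)}$-sparse linear function of $(x_k,x_{k+1})$.

\emph{Step 2: Joining two levels.}
We claim that for $k<t$,
\begin{equation}\label{EQ:join}
\omega_k(z)\le16\theta,\qquad\text{where }\theta=\omega_k'(z,z')+\omega_{k+1}(z').
\end{equation}
We may assume that $\theta<1/16$. Let $(x_k,\tilde x_{k+1})$ attain the minimum in
$\omega_k'$, and let $(x_{k+1},\dots,x_t)$ attain the minimum in $\omega_{k+1}$. Then
$\|E_{k+1}(\tilde x_{k+1}-x_{k+1})\|\le\theta$, so \eqref{EQ:close} gives
$|\tilde x_{k+1}-x_{k+1}|\le\theta n_k/w_k^2$. As $P_k$ is $w_k$-sparse, replacing
$\tilde x_{k+1}$ by $x_{k+1}$ increases $w_k|P_kx|/n_k$ by at most $\theta$. Hence
$(x_k,\dots,x_t)$ shows that $\omega_k(z)\le2\theta$.

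\emph{Step 3: Joining all levels.}
By decreasing induction, we construct tests $T_k$ that enforce $\omega_k$ with
soundness $c_0$, satisfy $\ell_k\le|T_k|\le K_2\ell_k$, and are outputs of
Lemma~\ref{LM:gap}. Here $K_2=6K^6$, with $K$ as in that lemma. Obtain $T_t$ by
applying the lemma to $S_t$.

Given $T_{k+1}$, \eqref{EQ:decay} and the lower bound on $j$ give $|T_{k+1}|\le\ell_k$.
Concatenate $S_k$ with $\lceil|S_k|/|T_{k+1}|\rceil$ repetitions of the list $T_{k+1}$,
identifying the input of $T_{k+1}$ with $z'$. Regard only $z$ as the input of the new
list. Each of the two parts is at least a third of it, so by \eqref{EQ:join} it
enforces $\omega_k$ with soundness $c_0/48$. It has at most $6\ell_k$ equations. Six
applications of Lemma~\ref{LM:gap} give $T_k$.

In the concatenated list, the proof variables of $T_{k+1}$ have load
$O(|T_k|/|T_{k+1}|)$, and all others have load at most $w_k^{O(1)}$. By
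Lemma~\ref{LM:gap}(iv), the vectors $u_k=(E_kx_k,\pi_k)$, where $\pi_k$ is the honest
proof for $T_k$, satisfy the hypotheses of Lemma~\ref{LM:extend} with $N_k=2|T_k|$. Let
$\calC'$ be the resulting extension, and let $T=T_j$, acting on $u_j$. Then (i) holds.

\emph{Step 4: Soundness.}
Let $y$ be as in (ii). Let $x_j^\circ$ be the part of $y_j$ belonging to $\calC$, and
let $z$ be the input of $T$ in $y_j$. Then $\omega_j(z)\le\eta/c_0<1$, so there are
$x_j,\dots,x_t$ with $\|z-E_jx_j\|+\dft_j(x)\le\eta/c_0$. Lemma~\ref{LM:extend}(ii)
gives $\|z-E_jx_j^\circ\|\le\eta$. Hence $|x_j-x_j^\circ|=O(\eta n_j)$, by
\eqref{EQ:close}.

Complete $x$ to a word for $\calC$ by setting $x_k=y_k$ for $k<j$. Then $P_kx=P_k'y$ for
$k<j-1$, and $|P_{j-1}x|\le|P_{j-1}'y|+O(w_j\eta n_j)$. Therefore
$\dft_{k_0}(x)=O(w_j^2\eta)$, which is at most $w_j^K\eta<1$ for large $K$. Apply (L) to
$x$, and extend the resulting codeword to $y^*\in\calC'$.
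\end{proof}

\section{Proof of Theorem~\ref{TH:main}}\label{sec:proof}

\subsection{The Code}

Let $K_0\ge2$ be an absolute integer such that the extensions in
Proposition~\ref{PR:distance} and Theorem~\ref{TH:deep} multiply the exponent by at most
$K_0$. Fix $k_0$ as in Proposition~\ref{PR:tower}(iii). Then fix an integer $J$ that is
large in terms of $\veps$ and $k_0$. For $i\ge0$, put
\[
\alpha_i=K_0^i\alpha_0,\qquad j_i=J\alpha_i^2,\qquad
W_i=2^{\alpha_ij_i^{3/2}}=2^{j_i^2/\sqrt J}.
\]
Let $t\ge j_1$, and let $r$ be the largest index with $j_r\le t$. Since
$n_k/n_{k+1}\ge2^k$ and $j_i\ge2k_0$, we have $n_{j_i}\le2^{-j_i^2/4}N$ for $i\le r$.
Also $W_{i+1}=W_i^{K_0^4}$. So for any absolute constant $K$, taking $J$ large ensures
that
\begin{equation}\label{EQ:sum}
\sum_{i=0}^rW_{i+1}^Kn_{j_i}\le\sum_{i\ge0}2^{-j_i^2/8}N\le\veps N/2.
\end{equation}

\begin{construction}
Let $\calC_0$ be the extension of $\calC_*$ from level $j_0$ given by
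Proposition~\ref{PR:distance}. It has exponent $\alpha_1$. For $i=1,\dots,r$, apply
Theorem~\ref{TH:deep} to $\calC_{i-1}$, with $\alpha=\alpha_i$ and $j=j_i$. This gives an
extension $\calC_i$ of exponent $\alpha_{i+1}$, and a test $T^{(i)}$. Put $C=\calC_r$.
\end{construction}

The levels $k<j_{i+1}$ of $C$, and their checks, are those of $\calC_i$.

\subsection{Rate, Distance and Complexity}

By Lemma~\ref{LM:extend}(iii) and \eqref{EQ:decay}, the extension from level $j_i$ adds
at most $W_i^{O(1)}n_{j_i}$ coordinates and gates. By \eqref{EQ:sum} and
Proposition~\ref{PR:tower}, the code $C$ has length $n\le(1+\veps)N$ and a systematic
encoder with $O_\veps(N)$ gates. The depth is $O(t^2)+\sum_{i\le r}O(\alpha_it^{3/2})$.
This is $O(t^2)$ because $\alpha_r\le\sqrt t$, and $t^2\le4\log_2N$. The distance and the
decoder come from Proposition~\ref{PR:distance}, where $\delta_1$ now depends only on
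$\veps$. Every step of the construction takes time polynomial in $N$.

To reach the prescribed dimension, first let $p_k$ be the least prime above $2^k$, and
write $N(t)$ for the resulting dimension. Choose $t$ with $N(t)\le N_*<N(t+1)$. Replace
$p_{t-1}$ by the least prime $p\ge p_{t-1}$ that makes $N\ge N_*$. We have
$|\SL_3(\Z/p)|\sim p^8$, and the ratio of consecutive primes tends to $1$. So
$N=(1+o(1))N_*$ and $p\le(1+o(1))p_{t-1}p_t<8^{t-1}$, as required.

\subsection{Local Testability}

Write $P_k$ for the checks of $C$. With probability $2^{-k-1}$, the tester checks a
random row of $P_k$, for $k_0\le k\le t$. With probability $2^{-i-1}$, it checks a random
equation of $T^{(i)}$, for $1\le i\le r$. Otherwise it accepts. It accepts all codewords.
The checks of the levels $k<j_0$ have weight at most $W_0$, and all other equations have
weight at most $3$. So the number of queries depends only on $\veps$.

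Let $y$ be a word that is rejected with probability $\eta$. We claim that there is an
absolute $K$ such that, with $\Lambda_i=W_i^K$, the following holds for $1\le i\le r+1$:
\begin{itemize}
\item[$(*)$] If $\Lambda_i\eta<1$, then there is $y^{(i)}\in C$ with
$|y_k-y_k^{(i)}|\le\Lambda_i\eta\,n_k$ for all levels $k<j_i$.
\end{itemize}
Indeed, for $k\le\min\{j_i,t\}$ the matrix $P_k$ has at most $W_i^{K_0}n_k$ rows. Hence
$|P_ky|/n_k\le2^{k+1}W_i^{K_0}\eta$. If $i\le r$, we also have
$\rej_{T^{(i)}}(y)\le2^{i+1}\eta$. In that case apply Theorem~\ref{TH:deep}(ii) to the
restriction of $y$ to the coordinates of $\calC_i$, and extend the resulting codeword to
$C$. If $i=r+1$, then $t<j_i$, and $(*)$ follows directly from (L) for $C$.

If $\Lambda_1\eta\ge\delta_1/2$, then $\eta$ is bounded below in terms of $\veps$, and we
are done. Assume otherwise, and put $y^*=y^{(1)}$. We bound $|y-y^*|$ level by level,
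using $\sum_kn_k\le N$. The levels $k<j_1$ contribute at most $\Lambda_1\eta N$. Now let
$2\le i\le r+1$, and let $k$ be a level with $j_{i-1}\le k<j_i$.

Suppose first that $\Lambda_i\eta<\delta_1/2$. By $(*)$, the codewords $y^{(i)}$ and $y^*$
differ in fewer than $\delta_1N$ coordinates of the levels up to $j_0$. By
Proposition~\ref{PR:distance} they are equal, so $|y_k-y_k^*|\le\Lambda_i\eta\,n_k$.

Suppose next that $\Lambda_i\eta\ge\delta_1/2$. Level $k$ has at most $W_in_k$
coordinates, so $|y_k-y_k^*|\le(2/\delta_1)\Lambda_iW_i\,\eta\,n_k$.

The second bound therefore holds in both cases. Summing over $k$ and using
\eqref{EQ:sum}, we obtain
\[
|y-y^*|\le\Lambda_1\eta N+\frac{4\eta}{\delta_1}\sum_{i=2}^{r+1}W_i^{K+1}n_{j_{i-1}}
\le\Bigl(\Lambda_1+\frac2{\delta_1}\Bigr)\eta N.
\]
Hence $\eta\ge\mu\dist(y,C)$, with $\mu>0$ depending only on $\veps$.

Finally, we obtain $q=3$. Choose $k_0$ and $J$ for $\veps=1/2$. After constructing
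$\calC_0$, apply Lemma~\ref{LM:extend} to it with $j=k_0$, empty vectors $u_k$ and
$N_k=n_k$. Enlarge $K_0$ in advance so that the result still has exponent $\alpha_1$. This
adds $O(N)$ coordinates and gates, by \eqref{EQ:decay}, and all checks now have weight at
most $3$. The rest of the proof is unchanged. \qed

\begin{remark}
The tester queries the deep levels far more often than their length would suggest. The
definition of an LTC allows this. We have not shown that one can also require every
coordinate to be queried with probability $O(1/n)$. The constants in
Theorem~\ref{TH:main} are very large, and we have not tried to optimize them.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABNNR} N. Alon, J. Bruck, J. Naor, M. Naor and R. Roth. Construction of
asymptotically good low-rate error-correcting codes through pseudo-random graphs.
\emph{IEEE Trans. Inform. Theory} 38, 1992.

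\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H{\aa}stad, M. Kiwi and M. Sudan.
Linearity testing in characteristic two. \emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem{BGKSV} E. Ben-Sasson, V. Guruswami, T. Kaufman, M. Sudan and M. Viderman.
Locally testable codes require redundant testers. \emph{SIAM J. Comput.} 39, 2010.

\bibitem{BS} E. Ben-Sasson and M. Sudan. Short PCPs with polylog query complexity.
\emph{SIAM J. Comput.} 38, 2008.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with
applications to numerical problems. \emph{J. Comput. System Sci.} 47, 1993.

\bibitem{DDS} Y. Dikstein, I. Dinur and S. Sivan. The linear time encoding scheme fails
to encode. arXiv:2312.16125.

\bibitem{Din} I. Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54, 2007.

\bibitem{DELLM} I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes. Locally testable
codes with constant rate, distance, and locality. STOC 2022. arXiv:2111.04808.

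\bibitem{DHLV} I. Dinur, M.-H. Hsieh, T.-C. Lin and T. Vidick. Good quantum LDPC codes
with linear time decoders. STOC 2023. arXiv:2206.07750.

\bibitem{DSW} I. Dinur, M. Sudan and A. Wigderson. Robust local testability of tensor
products of LDPC codes. RANDOM 2006.

\bibitem{EK} S. Evra and T. Kaufman. Bounded degree cosystolic expanders of every
dimension. STOC 2016.

\bibitem{FK22} U. A. First and T. Kaufman. On good $2$-query locally testable codes from
sheaves on high dimensional expanders. arXiv:2208.01778.

\bibitem{FK24} U. A. First and T. Kaufman. Cosystolic expansion of sheaves on posets with
applications to good $2$-query locally testable codes and lifted codes.
arXiv:2403.19388.

\bibitem{GJ} W. Gay and F. Granha Jeronimo. Constant-query PCPs of length $O(n\log n)$
for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.

\bibitem{GI} V. Guruswami and P. Indyk. Linear-time encodable/decodable codes with
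near-optimal rate. \emph{IEEE Trans. Inform. Theory} 51, 2005.

\bibitem{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky. Isoperimetric inequalities for
Ramanujan complexes and topological expanders. \emph{Geom. Funct. Anal.} 26, 2016.

\bibitem{LZ} A. Leverrier and G. Z\'emor. Quantum Tanner codes. FOCS 2022.

\bibitem{Lub} A. Lubotzky. \emph{Discrete Groups, Expanding Graphs and Invariant
Measures}. Birkh\"auser, 1994.

\bibitem{Mei} O. Meir. Combinatorial construction of locally testable codes.
\emph{SIAM J. Comput.} 39, 2009.

\bibitem{PK} P. Panteleev and G. Kalachev. Asymptotically good quantum and locally
testable classical LDPC codes. STOC 2022. arXiv:2111.03654.

\bibitem{RS} J. Radhakrishnan and M. Sudan. On Dinur's proof of the PCP theorem.
\emph{Bull. Amer. Math. Soc.} 44, 2007.

\bibitem{Spi95} D. A. Spielman. \emph{Computationally Efficient Error-Correcting Codes
and Holographic Proofs}. PhD thesis, MIT, 1995.

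\bibitem{Spi96} D. A. Spielman. Linear-time encodable and decodable error-correcting
codes. \emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem{Vid13} M. Viderman. Strong LTCs with inverse poly-log rate and constant
soundness. FOCS 2013. ECCC TR13-022.

\bibitem{Vid15} M. Viderman. A combination of testability and decodability by tensor
products. \emph{Random Structures Algorithms} 46, 2015. ECCC TR11-087.

\bibitem{Zem} G. Z\'emor. On expander codes. \emph{IEEE Trans. Inform. Theory} 47, 2001.

\end{thebibliography}
\end{document}
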